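\documentclass[reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\hh}{\mathbb{H}}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Kcal}{\mathcal{K}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\Ncal}{\mathcal{N}}
\newcommand{\Pcal}{\mathcal{P}}
\newcommand{\Tcal}{\mathcal{T}}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Nred}{N_{red}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pa}{par}
\DeclareMathOperator{\area}{area}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
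\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\title[Mass Equidistribution Beyond a Logarithmic Rate]{Hecke Eigenvalues at Small Primes and Mass Equidistribution Beyond a Logarithmic Rate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the mass of an individual holomorphic Hecke eigenform of large weight $k$ on a compact arithmetic surface. We show that it equidistributes at the rate $\exp(-(\log k)^{1/200})$, which beats every power of $\log k$, unless nearly all of its Hecke eigenvalues at primes of size $\sqrt{\log k}$ are close to zero. The same holds for Hecke--Maass forms. Under this condition we also go beyond weak subconvexity for the associated triple product $L$-functions, and we equidistribute mass and zeros in balls smaller than any power of $1/\log k$. The main new tool is an uncertainty principle on products of Hecke trees, which we deduce from a large sieve inequality for quaternion division algebras.
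\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma\subset\SL_2(\rr)$ be a congruence Fuchsian group, and let $\nu$ be the hyperbolic probability measure on $\Gamma\backslash\hh$. A cuspidal holomorphic Hecke eigenform $f$ of even weight $k$, once suitably scaled, gives a second probability measure
\[
d\mu_f=|f(z)|^2(\Im z)^k\,d\nu .
\]
The holomorphic counterpart of the quantum unique ergodicity conjecture of Rudnick and Sarnak \cite{RS} predicts that the two measures agree in the limit.

\begin{conj}[Mass Equidistribution]\label{conj:mass}
For every $\psi\in C_c^\infty(\Gamma\backslash\hh)$ we have $\mu_f(\psi)\to\nu(\psi)$ as $k\to\infty$.
\end{conj}

One expects the convergence to be polynomially fast.

\begin{conj}[Effective Mass Equidistribution]\label{conj:eff}
There are $\delta>0$ and $s$ such that $|\mu_f(\psi)-\nu(\psi)|\ll k^{-\delta}\norm{\psi}_{W^{s,2}}$.
\end{conj}

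By Watson's formula \cite{Watson}, the second conjecture is a subconvexity problem for the triple product $L$-values $L(1/2,f\times f\times\Phi)$, where $\Phi$ is a Maass form. Our aim is to prove, for an individual form on a compact surface, a rate that lies strictly between the logarithmic rates now available and the polynomial rate of Conjecture \ref{conj:eff}. We need one assumption on $f$, which only concerns its Hecke eigenvalues at primes below $\sqrt{\log k}$.

For $\SL_2(\zz)$, Conjecture \ref{conj:mass} is a theorem of Holowinsky and Soundararajan \cite{HS}. They combine two estimates, each of which succeeds under a hypothesis on the eigenvalues $\lambda_f(p)$ for $p\le k$. One is the sieve bound of Holowinsky \cite{Hol}. The other is the weak subconvexity bound of Soundararajan \cite{Sound}, which reads
\begin{equation}\label{eq:weak}
L(1/2,f\times f\times\Phi)\ll_{\Phi,\epsilon}\frac{k}{(\log k)^{1-\epsilon}}.
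\end{equation}
The outcome is a saving of a small power of $\log k$; see also \cite{LMR}. For Hecke--Maass forms, Lindenstrauss \cite{Lin} proved equidistribution on compact arithmetic surfaces without a rate. Logarithmic rates on the modular surface were obtained very recently by Huang \cite{Huang}, Thorner \cite{Thorner} and Zenz \cite{Zenz}. Power savings are known for dihedral forms \cite{Sarnak}, on average \cite{LS}, and outside thin exceptional sets by zero density estimates \cite{BTZ}.

On a compact surface the sieve half of the argument of \cite{HS} is missing. Nelson \cite{Nelson} reduced Conjecture \ref{conj:mass} in this case to cancellation in sums of Hecke eigenvalues along irreducible quadratic polynomials, and explained why the sieve cannot supply it. Creech \cite{Creech}, whose paper is the starting point for this one, obtained that cancellation on average over weights in windows of length $k^{1/3+\epsilon}$, and deduced Conjecture \ref{conj:eff} for almost all forms. For an individual non-dihedral form of growing weight or eigenvalue, on any surface, we know of no earlier method that saves more than a power of the logarithm without assuming something about the zeros or the size of an $L$-function.

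The argument here works with the period itself and uses no Fourier expansion of $f$. We view $f$ as a function on a product of Hecke trees and damp its correlations exponentially in the distance. Because $k$ is large, a fairly mild damping makes $f$ behave like a square-summable function on the trees. Because the damping is mild, enough of the Hecke eigenvalues survives to place this function in a very thin part of the spectrum of the trees. We then prove an uncertainty principle: multiplication by a smooth automorphic function of mean zero moves that part of the spectrum almost entirely off itself.

Several ingredients have precedents. The damping kernel is Haagerup's \cite{Haa}, and the passage from square-summable matrix coefficients to operator norms by taking high powers is that of Cowling, Haagerup and Howe \cite{CHH}. Applying a spectral gap to a product of translates of $f$ after Cauchy--Schwarz follows Venkatesh \cite{Ven}. Hecke trees were used to study quantum limits in \cite{Lin,BL,BLL}. Our assumption plays the role that a supply of small split primes plays in problems of Linnik type \cite{Ven,BBR}.

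Implied constants, and the letter $C$, may depend on the surface but on nothing else unless a subscript says so. The value of $C$ may change from line to line. We write $\Omega(n)$ for the number of prime factors of $n$ counted with multiplicity.

\subsection{Quaternion Algebras, Hecke Operators, and Trees}\label{subsec:trees}

Fix a quaternion division algebra $\Acal$ over $\qq$ of discriminant $d_\Acal$, an isomorphism $\Acal\otimes\rr\cong M_2(\rr)$, and a maximal order $R$. From now on $\Gamma$ is the group of elements of $R$ of reduced norm one. Put $G=\SL_2(\rr)$ and $X=\Gamma\backslash G$. This is a compact connected space, and we give it the invariant probability measure $dg$. We write $\pi$ for right translation on $L^2(X)$, and $L^2_0(X)$ for the functions of mean zero.

Let $Z_1,Z_2,Z_3$ be the standard generators of the Lie algebras of the three Iwasawa subgroups of $G$, viewed as left-invariant vector fields. The norms $\norm{\phi}_{W^{s,2}}$ and $\norm{\phi}_{C^s}$ are the sums of the $L^2$ norms and of the sup norms of $D\phi$, over all monomials $D$ of degree at most $s$ in the $Z_j$. Since $\dim X=3$, we have $\norm{\phi}_{C^2}\ll\norm{\phi}_{W^{4,2}}$. Functions on $\Gamma\backslash\hh$ are pulled back to $X$.

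Let $\Pcal$ be a finite set of primes not dividing $d_\Acal$. For $p\in\Pcal$ identify $R\otimes\zz_p$ with $M_2(\zz_p)$, and let $\Tcal_p$ be the $(p+1)$-regular tree of homothety classes of lattices in $\qq_p^2$. Let $\Tcal=\prod_{p\in\Pcal}\Tcal_p$ be the product of the vertex sets, with base point $o$ given by the standard lattices. If $d_p$ is the distance in $\Tcal_p$, we put
\[
n(x,y)=\prod_{p\in\Pcal}p^{d_p(x_p,y_p)},\qquad d(x,y)=\Omega(n(x,y)),\qquad \Sigma_n(x)=\{y\in\Tcal:n(x,y)=n\}.
\]
Here and below, $n$ is composed of primes from $\Pcal$.

Let $\Gamma_\Pcal$ be the group of units of positive norm in $R[1/p:p\in\Pcal]$. It acts on each tree, and it acts on $G$ by $\gamma\cdot g=\gamma g/\sqrt{\Nred(\gamma)}$. The stabilizer of $o$ consists of scalar multiples of elements of $\Gamma$. Every left ideal of $R$ has a generator of positive norm \cite[Chapter 28]{Voight}, and in terms of the trees this says the following.

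\begin{lemma}[Eichler]\label{lem:eichler}
For each $w\in\Sigma_n(o)$ there is $\gamma\in R$ with $\Nred(\gamma)=n$ and $\gamma w=o$. In particular $\Gamma_\Pcal$ is transitive on $\Tcal$.
\end{lemma}

Hence a function $\phi$ on $X$ has a unique extension to a $\Gamma_\Pcal$-invariant function $\phi(g,y)$ on $G\times\Tcal$ with $\phi(g,o)=\phi(g)$. This extension respects products, right translations and left-invariant derivatives. The Hecke operators become
\[
(S_n\phi)(g,x)=\sum_{y\in\Sigma_n(x)}\phi(g,y),\qquad T_p=p^{-1/2}S_p .
\]
They are self-adjoint on $L^2(X)$ and commute with $\pi$. We have $S_{nn'}=S_nS_{n'}$ for coprime $n,n'$, and $S_{p^r}$ is a polynomial of degree $r$ in $T_p$. The Jacquet--Langlands correspondence \cite{JL} and the bound $7/64$ of Kim and Sarnak \cite[Appendix 2]{Kim} give the following spectral gap.

\begin{lemma}\label{lem:gap}
The norm of $S_{p^r}$ on $L^2_0(X)$ is at most $2(r+1)p^{39r/64}$.
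\end{lemma}

A holomorphic form $f$ of weight $k$ lifts to the function $F(g)=f(gi)j(g,i)^{-k}$ on $X$. A Maass form $f$ lifts to $F(g)=f(gi)$, and in that case $d\mu_f=|f|^2d\nu$. We always take $\norm{F}_2=1$, so that $\mu_f(\psi)=\int_X\psi|F|^2$. For a Hecke eigenform we write $T_pF=\lambda_f(p)F$. Deligne's bound for holomorphic forms is then $|\lambda_f(p)|\le2$.

\subsection{Statements of the Main Theorems}

We call a Hecke eigenform $f$ \emph{$P$-regular} if
\[
\#\left\{P/2<p\le P:\ p\nmid d_\Acal,\ |\lambda_f(p)|\ge P^{-1/100}\right\}\ \ge\ P^{99/100}.
\]

\begin{thm}\label{thm:main}
Let $f$ be a holomorphic Hecke eigenform of weight $k$, or a Hecke--Maass form of eigenvalue $1/4+k^2$, on $\Gamma\backslash\hh$. Suppose that $f$ is $P$-regular for some $2\le P\le(\log k)^{1/2}$. Then for every $\psi\in C^\infty(\Gamma\backslash\hh)$,
\begin{equation}\label{eq:main}
|\mu_f(\psi)-\nu(\psi)|\ll\exp\left(-P^{1/100}\right)\norm{\psi}_{W^{7,2}}.
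\end{equation}
In particular, $P=(\log k)^{1/2}$ gives the rate $\exp(-(\log k)^{1/200})$.

More generally, let $\Pcal$ be a set of at least $P^{99/100}$ primes in $(P/2,P]$ not dividing $d_\Acal$, and fix signs $\epsilon_p=\pm1$. Then \eqref{eq:main} holds for every normalized linear combination $f$ of eigenforms of weight $k$ (or of eigenvalue $1/4+k^2$) whose eigenvalues all satisfy $\epsilon_p\lambda(p)\ge P^{-1/100}$ for $p\in\Pcal$.
\end{thm}

\begin{remark}
A form fails to be $P$-regular only if its eigenvalues are polynomially small at all but a polynomially small proportion of the primes in $(P/2,P]$. For fixed $P$ and growing weight, the $\lambda_f(p)$ become independent with bounded densities \cite{Serre}. The limiting proportion of forms that fail is therefore exponentially small in $P$, although it is positive. Nothing is assumed about larger primes, about $L(1,\Sym^2f)$, or about zeros of $L$-functions.
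\end{remark}

\begin{remark}
Theorem \ref{thm:main} falls short of Conjecture \ref{conj:eff} in two ways. The saving is not a power of $k$, and we have not been able to remove the regularity assumption. The usual remedy for small $\lambda_f(p)$ is to pass to $\lambda_f(p^2)$, but that eigenvalue is damped twice and can then no longer be detected. The proof also needs $\Acal$ to be a division algebra, so we claim nothing for $\SL_2(\zz)$. We have not optimized the exponents.
\end{remark}

Keeping $P$ fixed, we see that any counterexample to Conjecture \ref{conj:mass} has to be extremely degenerate.

\begin{cor}\label{cor:seq}
Let $(f_j)$ be holomorphic Hecke eigenforms with weights tending to infinity, and suppose that $\mu_{f_j}$ does not tend to $\nu$. Then along a subsequence the limits $\lambda(p)=\lim_j\lambda_{f_j}(p)$ exist for all $p\nmid d_\Acal$ and satisfy $\sum_{p\le x}|\lambda(p)|\ll x^{99/100}$, with a constant depending on the sequence.
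\end{cor}

Taking $P$ as large as possible, we improve on \eqref{eq:weak}.

\begin{cor}[Beyond Weak Subconvexity]\label{cor:L}
Let $\Phi$ be a nonconstant even Hecke--Maass form on $\Gamma\backslash\hh$ fixed by the Atkin--Lehner involutions. If $f$ is a $(\log k)^{1/2}$-regular holomorphic Hecke eigenform of weight $k$, then
\[
L(1/2,f\times f\times\Phi)\ll_\Phi k\exp\left(-(\log k)^{1/200}\right).
\]
\end{cor}

The rate also lets us work in very small balls.

\begin{cor}[Mass and Zeros at Small Scales]\label{cor:small}
Let $f$ be a $P$-regular holomorphic Hecke eigenform of weight $k$, where $2\le P\le(\log k)^{1/2}$, and put $\delta=\exp(-P^{1/100})$. Let $B\subset\hh$ be any ball of radius between $\delta^{1/16}$ and $1$. Then the mean value of $|f(z)|^2(\Im z)^k$ on $B$ is $1+O(\delta^{1/16})$, and the number of zeros of $f$ in $B$, counted with multiplicity, is
\[
\frac{k}{4\pi}\area(B)\left(1+O(\delta^{1/24})\right).
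\]
\end{cor}

\subsection{Outline of the Paper}

Section \ref{sec:proof} contains the proof of Theorem \ref{thm:main}. We fix parameters in Section \ref{subsec:param} and introduce the damping in Section \ref{subsec:damp}. In Section \ref{subsec:cutoff} we use regularity to insert a spectral cutoff on both sides of the test function. In Section \ref{subsec:compare} we use the size of $k$ to reduce the theorem to the uncertainty principle, a statement about operators on $\ell^2(\Tcal)$ in which $f$ no longer appears. Section \ref{subsec:break} breaks this operator into pieces, Section \ref{subsec:osc} bounds the main piece, and Section \ref{subsec:sieve} proves the large sieve inequality which that bound requires. The corollaries are deduced in Section \ref{sec:app}. Statements called lemmas are quoted from the literature, and all propositions are proved here.

\section{Mass Equidistribution}\label{sec:proof}

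\subsection{Reductions and Choice of Parameters}\label{subsec:param}

The first assertion of Theorem \ref{thm:main} is a special case of the second, so let $\Pcal$, $\epsilon_p$ and $f$ be as in the second, and let $F$ be the lift of $f$. If $P$ is bounded then \eqref{eq:main} follows from the Sobolev inequality. We may therefore assume throughout that $P$ is sufficiently large in terms of the surface. It suffices to bound $\int_X\Psi|F|^2$ for real $\Psi\in C^\infty(X)$ of mean zero.

Apart from its Hecke eigenvalues, we use only that $F$ is smooth, that it has mean zero, and that
\begin{equation}\label{eq:coeff}
\int_\Kcal|\langle\pi(h)F,F\rangle|^2dh\ll_\Kcal\frac1k\qquad\text{for every compact }\Kcal\subset G.
\end{equation}
To check \eqref{eq:coeff}, let $r$ be the distance from $i$ to $hi$. In the holomorphic case $F$ is a lowest weight vector, and $|\langle\pi(h)F,F\rangle|=\cosh(r/2)^{-k}$. In the Maass case the coefficient is the Legendre function $P_{-1/2+ik}(\cosh r)$, which is $O_\Kcal((1+kr)^{-1/2})$. In both cases we square and integrate against $\sinh r\,dr$.

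We set
\begin{equation}\label{eq:param}
\sigma=P^{-0.305},\quad \eta=\tfrac12P^{-0.315},\quad J=\lceil P^{0.01}\rceil,\quad q=\left\lfloor\frac{P^{0.99}}{5J}\right\rfloor\asymp P^{0.98},\quad M=\left\lceil\frac{12J}{\eta^2}\right\rceil\asymp P^{0.64}.
\end{equation}
After discarding some primes, we may suppose that $\Pcal$ is the disjoint union of $5J$ sets $\Pcal_1,\dots,\Pcal_{5J}$ of size $q$.

\subsection{Damping the Form}\label{subsec:damp}

Let $\Ccal$ be the space of $\Gamma_\Pcal$-invariant functions $K(g;x,y)$ on $G\times\Tcal\times\Tcal$ which are smooth in $g$ and vanish when $d(x,y)$ is large. For each $g$, the matrix $K(g;\cdot,\cdot)$ is a bounded operator $K_g$ on $\ell^2(\Tcal)$. Composing and taking adjoints for each $g$ makes $\Ccal$ a unital $*$-algebra, and we put
\[
\norm{K}=\sup_{g\in G}\norm{K_g}_{\ell^2(\Tcal)\to\ell^2(\Tcal)} .
\]
The algebra contains each $S_n$, as the kernel $1_{n(x,y)=n}$. It contains each $\phi\in C^\infty(X)$, as the diagonal kernel with entries $\phi(g,x)$. We define a linear functional on $\Ccal$ by
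\[
\omega(K)=\int_X\sum_{y\in\Tcal}K(g;o,y)\,\sigma^{d(o,y)}F(g,y)\overline{F(g,o)}\,dg .
\]
The damping factor $\sigma^{d(o,y)}$ has no effect on the quantity that we want, but it shrinks the Hecke eigenvalues:
\begin{equation}\label{eq:omega}
\omega(\phi)=\int_X\phi|F|^2,\qquad \omega(S_n)=\sigma^{\Omega(n)}\langle S_nF,F\rangle .
\end{equation}

\begin{prop}\label{prop:pos}
We have $\omega(1)=1$ and $\omega(K^*K)\ge0$ for all $K\in\Ccal$. Consequently
\[
|\omega(K_1^*K_2)|^2\le\omega(K_1^*K_1)\,\omega(K_2^*K_2).
\]
\end{prop}

\begin{proof}
For any $W\in\Ccal$ we have
\begin{equation}\label{eq:transport}
\int_X\sum_xW(g;o,x)\,dg=\int_X\sum_xW(g;x,o)\,dg .
\end{equation}
Indeed, split both sums according to the $\Gamma_\Pcal$-orbit of the pair of vertices. If $(x_1,x_2)$ has stabilizer $\Gamma'$, then by unfolding its orbit contributes $\int_{\Gamma'\backslash G}W(g;x_1,x_2)\,dg$ to each side. We apply \eqref{eq:transport} to
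\[
W(g;v,x)=\overline{K(g;x,v)F(g,v)}\sum_yK(g;x,y)F(g,y)\,\sigma^{d(v,y)},
\]
which gives
\[
\omega(K^*K)=\int_X\sum_{x,y}\overline{K(g;o,x)F(g,x)}\,K(g;o,y)F(g,y)\,\sigma^{d(x,y)}\,dg .
\]
It remains to see that $\sigma^{d(x,y)}$ is positive semidefinite, and it is enough to check this on one tree. Fix an end, and let $x=x_0,x_1,\dots$ be the ray from $x$ to it. The vectors $e_x=\sqrt{1-\sigma^2}\sum_{j\ge0}\sigma^j\delta_{x_j}$ satisfy $\langle e_x,e_y\rangle=\sigma^{d(x,y)}$.
\end{proof}

\subsection{Inserting a Spectral Cutoff}\label{subsec:cutoff}

Define the polynomial $\chi(t)=1-(1-t^2/4)^M$. For $|t|\le2$ we have
\begin{equation}\label{eq:chi}
0\le\chi(t)\le\min\{1,Mt^2/4\},\qquad\text{and}\qquad 1-\chi(t)\le e^{-3J}\ \text{ if }|t|\ge\eta .
\end{equation}
Our cutoff is the self-adjoint element $H\in\Ccal$ given by
\[
H=\prod_{i=1}^{5J}\chi(A_i),\qquad A_i=\frac1q\sum_{p\in\Pcal_i}\epsilon_pT_p .
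\]

\begin{prop}\label{prop:cutoff}
We have $\omega(\Psi)=\omega(H\Psi H)+O(e^{-J}\norm{\Psi}_\infty)$.
\end{prop}

\begin{proof}
We first show that
\begin{equation}\label{eq:H}
\omega(H^2)\le1,\qquad\omega((1-H)^2)\ll e^{-2J}.
\end{equation}
Write $F$ as an orthogonal sum of joint eigenvectors of the $T_p$. By \eqref{eq:omega}, the restriction of $\omega$ to polynomials in the $T_p$ is a convex combination of the functionals attached to these eigenvectors. In proving \eqref{eq:H} we may thus assume that $S_nF=s_nF$, with $s_n$ multiplicative. Then $\omega$ on $\cc[T_p:p\in\Pcal]$ is the tensor product of its restrictions to the algebras $\cc[T_p]$.

By Proposition \ref{prop:pos} and Hamburger's theorem, the restriction to $\cc[T_p]$ is integration against a probability measure $m_p$ on $\rr$. If $K=\sum_rK_rS_{p^r}$ with $K_r\in\cc$, then Cauchy--Schwarz and Lemma \ref{lem:gap} give
\[
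|\omega(K)|^2\le\sum_r|K_r|^2\,|\Sigma_{p^r}(o)|\cdot\sum_r\frac{\sigma^{2r}s_{p^r}^2}{p^r}\le\norm{K}^2\sum_r4(r+1)^2\big(\sigma^2p^{7/32}\big)^r\ll\norm{K}^2 .
\]
Since $\norm{T_p}\le2$ (see Section \ref{subsec:break}), the $2j$-th moment of $m_p$ is $O(4^j)$. Hence $m_p$ is supported in $[-2,2]$.

So under $\omega$ the $\epsilon_pT_p$ are independent random variables with values in $[-2,2]$ and means $\sigma\epsilon_p\lambda(p)\ge2\eta$. By Hoeffding's inequality \cite{Hoe}, the event $A_i\le\eta$ has probability at most $\exp(-q\eta^2/8)$. This is at most $e^{-3J}$, because $q\eta^2\asymp P^{0.35}$. As random variables we have $0\le H\le1$ and $(1-H)^2\le\sum_i(1-\chi(A_i))$. Therefore \eqref{eq:chi} gives $\omega((1-H)^2)\le10Je^{-3J}$, and \eqref{eq:H} follows.

Now write $\Psi-H\Psi H=(1-H)\Psi+H\Psi(1-H)$. For $c>\norm{\Psi}_\infty$ the function $c^2-\Psi^2$ is the square of a smooth real function, so $\omega(H\Psi^2H)\le\norm{\Psi}_\infty^2\,\omega(H^2)$. The proposition follows from \eqref{eq:H} and the Cauchy--Schwarz inequality of Proposition \ref{prop:pos}.
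\end{proof}

\subsection{Comparison with the Norm on the Trees}\label{subsec:compare}

The next proposition is where we use that $k$ is large. For a fixed form one would need $\sigma$ of size $P^{-1/2}$, and then the means $\sigma\lambda(p)$ above would be lost among the fluctuations.

\begin{prop}\label{prop:compare}
Suppose that $K\in\Ccal$ is supported on $n(x,y)\le k^{1/2}$. Then
\[
|\omega(K)|\ll 2^{P}\max_D\norm{DK},
\]
where $D$ runs over the monomials of degree at most $3$ in the $Z_j$, acting on the variable $g$.
\end{prop}

\begin{proof}
For smooth $\phi$ on $G$ we have $\phi(g)=\int_0^1((1+(t-1)Z_j)\phi)(ge^{tZ_j})\,dt$. Applying this for $j=1,2,3$ in turn and using Iwasawa coordinates, we find bounded compactly supported functions $\varphi_D$ on $G$ such that
\[
\phi(g)=\sum_D\int_G\varphi_D(h)\,(D\phi)(gh)\,dh .
\]
We use this formula for $K$ and then replace $g$ by $gh^{-1}$. This gives
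\[
\omega(K)=\sum_D\int_X\sum_y(DK)(g;o,y)\,\sigma^{d(o,y)}\kappa_D(g,y)\,dg,\qquad
\kappa_D(g,y)=\int_G\varphi_D(h)F(gh^{-1},y)\overline{F(gh^{-1},o)}\,dh .
\]
Since $\sum_y|(DK)(g;o,y)|^2\le\norm{DK}^2$, Cauchy--Schwarz yields
\begin{equation}\label{eq:V}
|\omega(K)|\le\sum_D\norm{DK}\Big(\sum_{n\le k^{1/2}}\sigma^{2\Omega(n)}V_D(n)\Big)^{1/2},\qquad V_D(n)=\int_X\sum_{y\in\Sigma_n(o)}|\kappa_D(g,y)|^2dg .
\end{equation}
Put $w_{h,h'}(g)=F(gh^{-1})\overline{F(gh'^{-1})}$. Opening the square, we find
\[
V_D(n)=\iint\varphi_D(h)\overline{\varphi_D(h')}\,\langle S_nw_{h,h'},w_{h,h'}\rangle\,dh\,dh' .
\]
The mean of $w_{h,h'}$ is $\langle\pi(h'h^{-1})F,F\rangle$. Separating it off gives
\[
|\langle S_nw_{h,h'},w_{h,h'}\rangle|\le|\Sigma_n(o)|\,|\langle\pi(h'h^{-1})F,F\rangle|^2+\norm{S_n}_{L_0^2}\norm{w_{h,h'}}_2^2 .
\]
By \eqref{eq:coeff} the first term contributes $O(|\Sigma_n(o)|/k)$ to $V_D(n)$. For the second term, we have
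\[
\iint|\varphi_D(h)\varphi_D(h')|\norm{w_{h,h'}}_2^2\,dh\,dh'=\int_X\Big(\int_G|\varphi_D(h)||F(gh^{-1})|^2dh\Big)^2dg\ll1,
\]
since $X$ is compact and so the inner integral is $O(\norm{F}_2^2)$ uniformly in $g$. Thus
\[
V_D(n)\ll k^{-1}|\Sigma_n(o)|+\norm{S_n}_{L^2_0}.
\]
We have $\sigma^{2\Omega(n)}|\Sigma_n(o)|\le n$ and $\sigma^2P^{39/64}=P^{-1/1600}$. By Lemma \ref{lem:gap}, the sum over $n$ in \eqref{eq:V} is
\[
\ll\sum_{n\le k^{1/2}}\frac nk+\prod_{p\in\Pcal}\Big(1+\sum_{r\ge1}2(r+1)P^{-r/1600}\Big)\le1+2^P .\qedhere
\]
\end{proof}

We now state the uncertainty principle. Its proof occupies Sections \ref{subsec:break}--\ref{subsec:sieve}.

\begin{prop}\label{prop:unc}
For every $\phi\in C^\infty(X)$ of mean zero, we have $\norm{H\phi H}\le e^{-J}\norm{\phi}_{W^{4,2}}$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main}, assuming Proposition \ref{prop:unc}]
Let $Y=H\Psi H$, which is self-adjoint, and let $m$ be the power of $2$ with $P\le m<2P$. Repeated use of Proposition \ref{prop:pos} gives $|\omega(Y)|^m\le\omega(Y^m)$.

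The polynomial $H$ has degree $10JM$ in the $T_p$, so $Y^m$ is supported on
\[
\log n(x,y)\le20JMm\log P\ll P^{1.65}\log P .
\]
Since $P$ is large and $P^2\le\log k$, this is less than $\frac12\log k$, and Proposition \ref{prop:compare} applies to $Y^m$.

Let $D$ be a monomial of degree at most $3$. As $H$ does not depend on $g$, the kernel $D(Y^m)$ is a sum of at most $m^3$ products of $m$ factors $H(D'\Psi)H$, with each $D'$ a monomial of degree at most $3$. Each $D'\Psi$ has mean zero. Propositions \ref{prop:compare} and \ref{prop:unc} therefore give
\[
|\omega(Y)|^m\ll2^Pm^3\left(e^{-J}\norm{\Psi}_{W^{7,2}}\right)^m .
\]
Taking $m$-th roots, we get $\omega(Y)\ll e^{-J}\norm{\Psi}_{W^{7,2}}$. By Proposition \ref{prop:cutoff} and \eqref{eq:omega}, the same bound holds for $\int_X\Psi|F|^2$. Since $J\ge P^{1/100}$, this is \eqref{eq:main}.
\end{proof}

\subsection{Breaking Up the Cutoff}\label{subsec:break}

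We fix $g\in G$ and work with operators on $\ell^2(\Tcal)=\bigotimes_p\ell^2(\Tcal_p)$. A function $\phi$ on $X$ now stands for multiplication by $\phi(g,\cdot)$. All of our bounds will be uniform in $g$.

Choose an end of each tree $\Tcal_p$. Each vertex then has one parent, namely its neighbour towards the end, and $p$ children. For squarefree $l$, let $\pa_l:\Tcal\to\Tcal$ replace the coordinates at the primes dividing $l$ by their parents. Define
\[
(a_lu)(v)=l^{-1/2}\sum_{\pa_l(y)=v}u(y),\qquad\text{so that}\qquad(a_l^*u)(y)=l^{-1/2}u(\pa_l(y)).
\]
Then $a_l=\prod_{p\mid l}a_p$, and
\[
T_p=a_p+a_p^*,\qquad a_pa_p^*=1 .
\]
In particular $\norm{T_p}\le2$, and so $0\le\chi(A_i)\le1$. The operator $E_p=a_p^*a_p$ is the orthogonal projection that averages over siblings in $\Tcal_p$. We put
\[
E_l^\perp=\prod_{p\mid l}(1-E_p),\qquad\alpha_i=\frac1q\sum_{p\in\Pcal_i}\epsilon_pa_p .
\]
The first step is to show that the range of $\chi(A_i)$ is almost contained in that of $\alpha_i^*$.

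\begin{prop}\label{prop:factor}
There are operators $B_i$ and $B_i'$, acting only on the coordinates in $\Pcal_i$, such that
\[
\chi(A_i)=\alpha_i^*B_i+B_i',\qquad\norm{B_i}\ll P^{0.32},\qquad\norm{B_i'}\ll P^{-0.17}.
\]
\end{prop}

\begin{proof}
We drop the index $i$. We have $\alpha\alpha^*-\alpha^*\alpha=q^{-2}\sum_p(1-E_p)\le1/q$. With $U=\alpha^*\alpha+1/q$, it follows that
\[
A^2=(\alpha+\alpha^*)^2\le2\alpha\alpha^*+2\alpha^*\alpha\le4U .
\]
By \eqref{eq:chi} we get $\chi(A)^2\le MU$, that is, $\lVert U^{-1/2}\chi(A)\rVert\le M^{1/2}$. We also have $\lVert\alpha U^{-1/2}\rVert\le1$ and $\lVert U^{-1/2}\rVert\le q^{1/2}$. Hence $B=\alpha U^{-1}\chi(A)$ and $B'=q^{-1}U^{-1}\chi(A)$ have norms at most $M^{1/2}$ and $(M/q)^{1/2}$, and $\alpha^*B+B'=\chi(A)$.
\end{proof}

We will use the first $J$ sets of primes on the left of $\phi$ and the other $4J$ on the right. Accordingly, write
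\[
H=H'H'',\qquad H'=\prod_{i\le J}\chi(A_i),\qquad H''=\prod_{J<i\le5J}\chi(A_i).
\]
For a set $I$ of indices, let $\Lcal(I)$ be the set of the $q^{|I|}$ integers obtained by multiplying one prime from each $\Pcal_i$ with $i\in I$. With $\epsilon_l=\prod_{p\mid l}\epsilon_p$, we put
\[
\alpha_I=\prod_{i\in I}\alpha_i=q^{-|I|}\sum_{l\in\Lcal(I)}\epsilon_la_l,\qquad\Mcal_I(\phi)=q^{-|I|}\sum_{l\in\Lcal(I)}\epsilon_l\,a_l\,\phi\,E_l^\perp .
\]
The second definition makes sense for any bounded function $\phi$ on $\Tcal$, and $\norm{\Mcal_I(\phi)}\le\norm{\phi}_\infty$. We call $\Mcal_I(\phi)$ the oscillating part of $\alpha_I\phi$. The following bound for it is proved in Section \ref{subsec:osc}.

\begin{prop}\label{prop:osc}
For $I\subset\{1,\dots,J\}$ and $\phi\in C^\infty(X)$, we have
\[
\norm{\Mcal_I(\phi)H''}\le C^JP^{-0.33|I|}\norm{\phi}_{C^2}.
\]
\end{prop}

\begin{proof}[Proof of Proposition \ref{prop:unc}]
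We have $\norm{H\phi H}\le\norm{H'\phi H''}$. Expanding $H'=\prod_{i\le J}(B_i^*\alpha_i+(B_i')^*)$ and using Proposition \ref{prop:factor}, we get
\begin{equation}\label{eq:left}
\norm{H\phi H}\le C^J\sum_{I\subset\{1,\dots,J\}}P^{-0.17(J-|I|)}\,P^{0.32|I|}\norm{\alpha_I\phi H''}.
\end{equation}

The operator $a_l\phi a_l^*$ is multiplication by the function $\phi_{[l]}(v)=l^{-1}\sum_{\pa_l(y)=v}\phi(g,y)$. Inserting $1=\prod_{p\mid l}(E_p+(1-E_p))$ on the right of $a_l\phi$, we find that $a_l\phi=\sum_{l=l_1l_2}a_{l_2}\phi_{[l_1]}E_{l_2}^\perp a_{l_1}$. Averaging over $l\in\Lcal(I)$ gives
\begin{equation}\label{eq:split}
\alpha_I\phi=\sum_{I=I_1\sqcup I_2}q^{-|I_1|}\sum_{l\in\Lcal(I_1)}\epsilon_l\,\Mcal_{I_2}(\phi_{[l]})\,a_l .
\end{equation}
Here $a_l$ is a contraction which commutes with $H''$.

The children of a vertex are its neighbours other than its parent. Hence
\[
\phi_{[l]}=\frac1l\sum_{l=l'l''}(-1)^{\Omega(l'')}\,(S_{l'}\phi)\circ\pa_{l''}.
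\]
Let $l\in\Lcal(I_1)$. The operator $\Mcal_{I_2}(S_{l'}\phi)H''$ does not move the coordinates at the primes dividing $l''$, so it is a direct sum of operators indexed by the values of those coordinates. Composing $S_{l'}\phi$ with $\pa_{l''}$ only replaces each summand by another summand. Thus Proposition \ref{prop:osc} remains valid for the composite.

Since $\phi$ and its derivatives have mean zero, Lemma \ref{lem:gap} gives
\[
\frac1l\sum_{l'\mid l}\norm{S_{l'}\phi}_{C^2}\ll\frac1l\sum_{l'\mid l}\norm{S_{l'}\phi}_{W^{4,2}}\le\norm{\phi}_{W^{4,2}}\prod_{p\mid l}\frac{1+4p^{39/64}}{p}\le C^JP^{-0.39|I_1|}\norm{\phi}_{W^{4,2}}.
\]
Combining this with \eqref{eq:left}, \eqref{eq:split} and Proposition \ref{prop:osc}, we obtain
\begin{align*}
\norm{H\phi H}&\le C^J\norm{\phi}_{W^{4,2}}\sum_{\{1,\dots,J\}=I_0\sqcup I_1\sqcup I_2}P^{-0.17|I_0|}\,P^{(0.32-0.39)|I_1|}\,P^{(0.32-0.33)|I_2|}\\
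&\le\big(3CP^{-0.01}\big)^J\norm{\phi}_{W^{4,2}}.
\end{align*}
For large $P$ this is at most $e^{-J}\norm{\phi}_{W^{4,2}}$.
\end{proof}

\subsection{The Oscillating Contribution}\label{subsec:osc}

Let $l,n$ be coprime squarefree integers and let $v\in\Tcal$. For $y\in\Sigma_l(v)$ and $w\in\Sigma_n(v)$, write $y*w\in\Sigma_{ln}(v)$ for the vertex that agrees with $y$ at the primes dividing $l$ and with $w$ at all other primes. The set $\Sigma_l(v)$ is a product over $p\mid l$ of sets of $p+1$ vertices. We call a function on it \emph{balanced} if, for each $p\mid l$, its sum over the coordinate at $p$ vanishes identically. The arithmetic input to Proposition \ref{prop:osc} is the following inequality, which we prove in Section \ref{subsec:sieve}.

\begin{prop}\label{prop:sieve}
Let $\Lcal\subset[1,L]$ and $\Ncal\subset[1,N]$ be sets of squarefree integers composed of primes from $\Pcal$, with $(l,n)=1$ for all $l\in\Lcal$ and $n\in\Ncal$. Let $g\in G$, $v\in\Tcal$ and $\phi\in C^\infty(X)$. For each $l\in\Lcal$, let $c_l$ be a balanced function on $\Sigma_l(v)$. Then
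\[
\sum_{n\in\Ncal}\sum_{w\in\Sigma_n(v)}\Big|\sum_{l\in\Lcal}\sum_{y\in\Sigma_l(v)}c_l(y)\,\phi(g,y*w)\Big|^2\ll(N+L^2)^2\norm{\phi}_{C^2}^2\sum_{l,y}|c_l(y)|^2 .
\]
\end{prop}

\begin{proof}[Proof of Proposition \ref{prop:osc}]
Let $r=|I|$. We may assume that $r\ge1$. We first show that for any set $I'\subset\{J+1,\dots,5J\}$ of size $2r$,
\begin{equation}\label{eq:core}
\norm{\Mcal_I(\phi)\alpha_{I'}^*}\le C^rP^{-0.97r}\norm{\phi}_{C^2}.
\end{equation}
Let $u\in\ell^2(\Tcal)$. By Cauchy--Schwarz,
\[
\norm{\Mcal_I(\phi)\alpha_{I'}^*u}^2\le q^{-2r}\sum_{n\in\Lcal(I')}\norm{\Mcal_I(\phi)a_n^*u}^2 .
\]
For $v\in\Tcal$ and $l\in\Lcal(I)$, define a function on $\Sigma_l(v)$ by
\[
c^v_l(y)=\begin{cases}q^{-r}\epsilon_l\,l^{-1/2}(E_l^\perp u)(y)&\text{if }\pa_l(y)=v,\\0&\text{otherwise.}\end{cases}
\]
It is balanced, because $E_l^\perp u$ sums to zero over each set of siblings at each $p\mid l$. Since every $y$ determines $v=\pa_l(y)$, we also have
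\[
\sum_v\sum_{l,y}|c_l^v(y)|^2\le q^{-r}(P/2)^{-r}\norm{u}^2 .
\]
The operators $a_n^*$ and $E_l^\perp$ commute. So for $w\in\Tcal$ and $v=\pa_n(w)$ we have
\[
(\Mcal_I(\phi)a_n^*u)(w)=n^{-1/2}\sum_{l\in\Lcal(I)}\sum_{y\in\Sigma_l(v)}c_l^v(y)\,\phi(g,y*w).
\]
The coefficients $c_l^v$ do not depend on $n$. We group the pairs $(n,w)$ according to $v$, and for each $v$ we apply Proposition \ref{prop:sieve} with $L=P^r$ and $N=P^{2r}$. This gives
\[
\norm{\Mcal_I(\phi)\alpha_{I'}^*u}^2\ll q^{-2r}(P/2)^{-2r}\cdot P^{4r}\norm{\phi}_{C^2}^2\cdot q^{-r}(P/2)^{-r}\norm{u}^2=\Big(\frac{8P}{q^3}\Big)^r\norm{\phi}_{C^2}^2\norm{u}^2 .
\]
As $P/q^3\asymp P^{-1.94}$, we have proved \eqref{eq:core}.

Now expand $H''=\prod_{i>J}(\alpha_i^*B_i+B_i')$ into $2^{4J}$ terms. Factors with different indices commute, and we have $\norm{B_i'}\le1$ and $\norm{\alpha_i^*B_i}=\norm{\chi(A_i)-B_i'}\le2$.

Suppose that a term has at least $2r$ factors $\alpha_i^*B_i$, and let $I'$ be the set of indices of $2r$ of them. The term is then $\alpha_{I'}^*$ times an operator of norm at most $C^JP^{0.64r}$. By \eqref{eq:core}, it contributes at most $C^JP^{-0.33r}\norm{\phi}_{C^2}$.

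Any other term has at least $4J-2r\ge2J$ factors $B_i'$. Its norm is at most $C^JP^{-0.34J}$, so the trivial bound for $\Mcal_I(\phi)$ is enough.
\end{proof}

\subsection{A Large Sieve for the Quaternion Algebra}\label{subsec:sieve}

We will deduce Proposition \ref{prop:sieve} from the large sieve in four dimensions, which we use in its dual form.

\begin{lemma}[Huxley \cite{Hux}]\label{lem:LS}
Let $\theta_j\in\rr^4/\zz^4$ be finitely many points whose mutual distances are at least $\delta$, where $0<\delta\le1$. For $Q\ge1$ and any $b_j\in\cc$,
\[
\sum_{\substack{\mathbf{m}\in\zz^4\\|\mathbf{m}|\le Q}}\Big|\sum_jb_j\,e(\mathbf{m}\cdot\theta_j)\Big|^2\ll(Q+\delta^{-1})^4\sum_j|b_j|^2,\qquad\text{where }e(t)=e^{2\pi it}.
\]
\end{lemma}

We apply it to the lattice $R\subset M_2(\rr)$, with the Euclidean norm $|\cdot|$ and the pairing $\tr(\gamma\theta)$. The dual lattice $R^\vee$ satisfies $R\subset R^\vee\subset d_\Acal^{-1}R$. In general, fractions with denominators at most $L$ are only $L^{-2}$ apart. The point of the proof is that the fractions which occur here are $\gg L^{-1}$ apart.

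\begin{proof}[Proof of Proposition \ref{prop:sieve}]
Fix a compact set $\Kcal\subset G$ with $\Gamma\Kcal=G$. Acting by an element of $\Gamma_\Pcal$, we may assume that $v=o$ and $g\in\Kcal$.

We begin by turning the outer sum into a sum over $R$. For each $w\in\Sigma_n(o)$, Lemma \ref{lem:eichler} provides $\gamma_w\in R$ of norm $n$ with $\gamma_ww=o$. Multiplying it on the left by an element of $\Gamma$, we arrange that $h_w=\gamma_w\cdot g$ lies in $\Kcal$. The elements $\gamma_w$ are distinct, and $|\gamma_w|\ll N^{1/2}$.

Identify $R/lR$ with $M_2(\zz/l)$ and $\Sigma_l(o)$ with $\mathbb{P}^1(\zz/l)$. The element $\gamma_w$ is a unit at every prime not dividing $n$. So it sends $y*w$ to the point of $\Sigma_l(o)$ obtained by letting $\gamma_w\bmod l$ act on $y\in\mathbb{P}^1(\zz/l)$. Choose a nonzero column vector on each line in each $\mathbb{F}_p^2$, and let $\tilde y\in(\zz/l)^2$ be the representative of $y$ obtained from these by the Chinese remainder theorem. For $h\in G$ and a column vector $x\in(\zz/l)^2$, put
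\[
\phi_l(h,x)=\begin{cases}\phi(h,[x])&\text{if $x$ is nonzero modulo every $p\mid l$,}\\0&\text{otherwise,}\end{cases}
\]
where $[x]\in\mathbb{P}^1(\zz/l)=\Sigma_l(o)$. Then $\phi(g,y*w)=\phi_l(h_w,\gamma_w\tilde y)$. The inner sum in the proposition is therefore $\Theta(h_w,\gamma_w)$, where for all $h\in G$ and all $\gamma\in R$ we define
\[
\Theta(h,\gamma)=\sum_{l\in\Lcal}\sum_{y}c_l(y)\,\phi_l(h,\gamma\tilde y).
\]

Next we expand in additive characters. Write $\phi_l(h,x)=\sum_\xi\hat\phi_l(h,\xi)e(\xi x/l)$, where $\xi$ runs over row vectors modulo $l$. By Parseval, $\sum_\xi|\hat\phi_l(h,\xi)|^2\le\norm{\phi}_\infty^2$. We get
\begin{equation}\label{eq:Theta}
\Theta(h,\gamma)=\sum_{l,y,\xi}c_l(y)\,\hat\phi_l(h,\xi)\,e\big(\tr(\gamma\theta)/l\big),
\end{equation}
where $\theta=\theta(l,y,\xi)\in R$ is any lift of the matrix $\tilde y\xi\in M_2(\zz/l)$. If $\xi\equiv0$ modulo some $p\mid l$, then $\tilde y\xi$ does not depend on the coordinate of $y$ at $p$. Those terms cancel because $c_l$ is balanced, and we remove them. In the remaining terms, $\theta$ has rank exactly one modulo every $p\mid l$, and its class modulo $l$ determines $y$ and $\xi$.

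We claim that the frequencies $\theta/l$ of the remaining terms are $\gg L^{-1}$ apart modulo $R^\vee$. Take two distinct triples $(l,y,\xi)$ and $(l',y',\xi')$, take any $\rho\in R^\vee$, and put
\[
\beta=\frac\theta l-\frac{\theta'}{l'}-\rho\in\Acal .
\]
If $\beta$ were zero, then looking at each $p\mid ll'$ would give $l=l'$ and $\theta\equiv\theta'\pmod l$, and the triples would coincide. So $\beta\ne0$. Since $\Acal$ is a division algebra, it follows that $\Nred(\beta)\ne0$.

We bound the denominator of $\Nred(\beta)$ one prime at a time. If $p\nmid d_\Acal ll'$, then $\beta$ is integral at $p$. If $p$ divides $d_\Acal$ or $(l,l')$, then $p\beta$ is integral at $p$, and hence so is $p^2\Nred(\beta)$. Finally suppose that $p$ divides just one of $l$ and $l'$, say $l$. Then $l\beta$ is integral at $p$ and congruent modulo $p$ to the singular matrix $\theta$. So $p$ divides $\Nred(l\beta)$, which means that $p\Nred(\beta)$ is integral at $p$. Altogether $d_\Acal^2\,ll'\Nred(\beta)$ is a nonzero integer. Therefore
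\[
|\beta|^2\ge|\Nred(\beta)|\ge(d_\Acal L)^{-2},
\]
which proves the claim.

Applying Lemma \ref{lem:LS} to \eqref{eq:Theta}, we obtain for every $h\in G$
\begin{equation}\label{eq:fixedh}
\sum_{\substack{\gamma\in R\\|\gamma|\le CN^{1/2}}}|\Theta(h,\gamma)|^2\ll(N+L^2)^2\norm{\phi}_\infty^2\sum_{l,y}|c_l(y)|^2 .
\end{equation}
It remains to remove the dependence of $h_w$ on $w$. Let $\Kcal'$ be a compact neighbourhood of $\Kcal$. The Sobolev inequality in dimension three gives
\[
|\Theta(h_w,\gamma_w)|^2\ll\sum_{\deg D\le2}\int_{\Kcal'}|(D\Theta)(h,\gamma_w)|^2dh,
\]
where $D$ acts on $h$. The function $D\Theta$ is obtained from $\Theta$ by replacing $\phi$ with $D\phi$. Summing over $n$ and $w$, and using \eqref{eq:fixedh} for each $D\phi$, we obtain the proposition.
\end{proof}

This completes the proof of Theorem \ref{thm:main}.

\section{Central Values and Small Scales}\label{sec:app}

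\begin{proof}[Proof of Corollary \ref{cor:seq}]
After passing to a subsequence, there are a smooth $\psi$ and an $\epsilon>0$ with $|\mu_{f_j}(\psi)-\nu(\psi)|\ge\epsilon$ for all $j$. By Deligne's bound and a diagonal argument, we may also assume that $\lambda_{f_j}(p)\to\lambda(p)\in[-2,2]$ for every $p\nmid d_\Acal$. Let $P$ be large in terms of $\epsilon$ and $\psi$. Theorem \ref{thm:main} shows that $f_j$ is not $P$-regular once $j$ is large. Hence fewer than $P^{99/100}$ primes in $(P/2,P]$ have $|\lambda(p)|>P^{-1/100}$, and so $\sum_{P/2<p\le P}|\lambda(p)|\le3P^{99/100}$. Summing over dyadic ranges gives the corollary.
\end{proof}

For the central values we use Watson's formula \cite[Theorem 3]{Watson}; see also \cite[Section 2]{Nelson}. The part of its archimedean factor that depends on $k$ is $|\Gamma(k-\frac12+it_\Phi)|^2/\Gamma(k)^2$ when the spectral parameter $t_\Phi$ is real, and in every case it is $\asymp_\Phi1/k$. The formula thus takes the following shape.

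\begin{lemma}[Watson]\label{lem:watson}
For $\Phi$ as in Corollary \ref{cor:L} and any holomorphic Hecke eigenform $f$ of weight $k$,
\[
L(1/2,f\times f\times\Phi)\asymp_\Phi k\,L(1,\Sym^2f)^2\,|\mu_f(\Phi)|^2 .
\]
\end{lemma}

\begin{proof}[Proof of Corollary \ref{cor:L}]
We have $\nu(\Phi)=0$, so Theorem \ref{thm:main} gives $|\mu_f(\Phi)|^2\ll_\Phi\exp(-2(\log k)^{1/200})$. We insert this in Lemma \ref{lem:watson}, along with the standard consequence $L(1,\Sym^2f)\ll(\log k)^3$ of Deligne's bound.
\end{proof}

The passage from mass to zeros in the last proof follows Rudnick \cite{Rud} and Lester, Matom\"aki and Radziwi\l\l\ \cite{LMR}.

\begin{proof}[Proof of Corollary \ref{cor:small}]
Both statements are trivial for bounded $P$, so assume that $\delta$ is small. Given a ball $B$ of radius $r\le1$ and $0<\epsilon\le1/2$, choose smooth functions $\psi_-\le1_B\le\psi_+$ on $\hh$ which agree with $1_B$ except within $\epsilon r$ of the boundary, and whose derivatives of order $j\le7$ are $O((\epsilon r)^{-j})$. Their sums over $\Gamma$ have $W^{7,2}$ norm $O(r(\epsilon r)^{-7})$. By Theorem \ref{thm:main}, the mean of $|f|^2(\Im z)^k$ on $B$ is $1+O(\epsilon+\delta\epsilon^{-7}r^{-8})$. For $r\ge2\delta^{1/8}$ we take $\epsilon=\delta^{1/8}/r$, and the mean becomes
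\begin{equation}\label{eq:ball}
1+O(\delta^{1/8}/r).
\end{equation}
This proves the first statement.

Let $u=\log(|f|(\Im z)^{k/2})$, let $dA$ be hyperbolic area, and let $\Delta=(\Im z)^2(\partial_x^2+\partial_y^2)$. For $\psi\in C_c^\infty(\hh)$, Green's formula gives
\begin{equation}\label{eq:green}
\sum_{f(z)=0}\psi(z)=\frac k{4\pi}\int_\hh\psi\,dA+\frac1{2\pi}\int_\hh u\,\Delta\psi\,dA .
\end{equation}
For each $z_0$, the function $u(z)+k\log\cosh(\frac12\operatorname{dist}(z,z_0))$ is subharmonic. So the mean of $u$ on the ball of radius $s\le1$ about $z_0$ is at least $u(z_0)-O(ks^2)$. Taking $s=k^{-1/2}$ and using Jensen's inequality, we find that $u\le\frac12\log k+O(1)$ everywhere.

Let $r_0=C_0\delta^{1/8}$ with $C_0$ a large constant. By \eqref{eq:ball}, every ball $B_0$ of radius $r_0$ contains a point $z_0$ with $u(z_0)\ge-1$. The ball of radius $2r_0$ about $z_0$ contains $B_0$. Combining the lower bound for the mean of $u$ on it with the upper bound for $u$, we see that the mean of $|u|$ on $B_0$ is $O(kr_0^2+\log k)=O(k\delta^{1/4})$.

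Now let $B$ have radius $r\ge\delta^{1/16}$. Covering the support of $\psi_\pm$ by $O(r^2/r_0^2)$ balls of radius $r_0$, we bound the last integral in \eqref{eq:green} by $O(k\delta^{1/4}\epsilon^{-2})$. The number of zeros in $B$ is therefore
\[
\frac k{4\pi}\area(B)\left(1+O\big(\epsilon+\delta^{1/4}\epsilon^{-2}r^{-2}\big)\right),
\]
and we take $\epsilon=\delta^{1/24}$.
\end{proof}

\end{document}
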